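\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[round]{natbib}
\usepackage[ruled,linesnumbered]{algorithm2e}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{\bf Spatial autoregressive model with latent homophily: sharp degree thresholds for estimating peer influence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Connected individuals may have similar outcomes because they influence each other, or because unobserved traits drive both their ties and their outcomes. We determine when the two can be separated from one observation of a network and its outcomes. The outcomes follow the Spatial AutoRegressive (SAR) model with arbitrary unobserved node effects and heteroskedastic errors. The edges are independent, with arbitrary probabilities of order at most $d/n$, where the average degree $d$ grows with the number of nodes $n$. We assume no rank, smoothness or eigenvalue gap, and no instrument is available. We prove that the peer influence parameter can be estimated uniformly consistently if and only if $d=o(\log^2n)$. For random dot product graphs of unrestricted dimension, this is possible if and only if $d=o(\log^4n)$. Below the thresholds we give an explicit estimator, built from non-backtracking walks, which never estimates the latent traits. A constant factor above them, homophily can imitate every level of influence, including none, and no estimator has asymptotically smaller worst-case error than one that ignores the data.
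\end{abstract}

\section{Introduction}

The SAR model \citep{ord} explains the outcome of each node by the average outcome of its neighbors and by the node's own characteristics. The coefficient $\rho$ of the neighborhood average measures peer influence. If the network is exogenous and nodes have about $d$ neighbors, quasi-maximum likelihood estimates $\rho$ at the rate $\sqrt{d/n}$ under regularity conditions \citep{lee}, and this rate cannot be improved in general \citep{hl24}. Social networks are rarely exogenous. People choose friends on the basis of traits that also affect outcomes, and \citet{st} showed that this latent homophily is generically confounded with influence.

The main response has been to learn the traits from the network and adjust for them. \citet{ms} do so for longitudinal outcomes in block and latent space models. \citet{jm} and \citet{auerbach} construct control functions from dense networks. \citet{pn} insert a spectral embedding into the SAR model and correct the likelihood for its estimation error. Their asymptotic theory treats the network as fixed and the measurement errors as independent, so it does not cover errors that are functions of the network. \citet{hl26} prove asymptotic normality of two-stage least squares with embedded positions, in low-rank networks under spectral and density conditions. All these methods need the relevant traits to be recoverable, and therefore favor dense networks.

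Other approaches use additional information: instruments built from covariates \citep{jochmans}, negative controls \citep{ett}, or sensitivity parameters \citep{clark}. Closest in spirit to our estimator, \citet{vsg} observed that latent homophily imposes inequality constraints on the observed distribution, and used these to test for contagion in longitudinal data on pairs.

\paragraph{Motivating problem:} A trait can be too weak to be recovered from the network and still strong enough to bias $\rho$. Influence creates a correlation of order $1/d$ between neighbors. So does a trait that changes edge probabilities by a relative amount $1/d$, whereas spectral methods only see changes of order $1/\sqrt d$. An analyst cannot rule out such traits by inspecting an embedding. The basic question is therefore whether $\rho$ can be estimated when \emph{nothing} is assumed about the number, strength or form of the latent traits.

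\paragraph{Contributions:} We answer this question for networks of growing degree. Uniformly consistent estimation is possible exactly when $d=o(\log^2n)$. For random dot product graphs (RDPGs), the network model of \citet{pn}, but with unrestricted dimension, it is possible exactly when $d=o(\log^4n)$. Thus the linear structure of the SAR model does separate influence from arbitrary homophily. It does so only in sparse networks, which is the opposite of the regime favored by adjustment methods. To our knowledge, neither direction of either threshold was known.

The positive result (Theorem \ref{upper}) rests on a statistic whose sign tells which of two candidate values of $\rho$ is correct, whatever the homophily. The negative result (Theorem \ref{lower}) rests on a latent space model whose traits, given the network, are conditional autoregressions. We combine these so that the entire law of the network and outcomes is asymptotically free of $\rho$.

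Several tools are borrowed. Non-backtracking walks and the Bethe Hessian are standard in community detection \citep{saade,blm,sm}, where they recover eigenvalues that stand out from the noise. We need them for the part of the spectrum hidden in the noise. Our sign argument is an elementary relative of the theory of Nevanlinna functions with one negative square \citep{kl}. Estimation by pairwise tests follows \citet{birge}, and lower bounds by moment matching follow \citet{lns}. Conditional autoregressions are due to \citet{besag}, and their role as spatial confounders is studied by \citet{sp} and \citet{tll}.

\section{Spatial autoregressive model with latent homophily}

We observe the symmetric adjacency matrix $A$ of a simple graph on $n$ nodes and an outcome vector $Y\in\mathbb R^n$. Let $d_i$ be the degree of node $i$, let $D=\mathrm{diag}(d_i)$, and let $L=D^{-1}A$, with zero rows for isolated nodes. The model is
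\begin{equation}\label{model}
Y=\rho LY+\mu+V,\qquad A_{ij}\sim\mathrm{Bernoulli}(P_{ij})\ \text{ independently for } i<j .
\end{equation}
Here $V$ is an error vector. The vector $\mu$ and the symmetric zero-diagonal matrix $P$ are nonrandom and unknown.

Homophily is expressed by leaving the relation between $\mu$ and $P$ unrestricted. For example, \citet{pn} take $\mu_i=U_i^T\beta+Z_i^T\gamma$ and $P_{ij}=U_i^TU_j$, with fixed latent positions $U_i$ and covariates $Z_i$. Block models, latent space models and bounded graphons are covered after conditioning on their latent variables.

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the spectral norm, and $R=\mu+V=(I-\rho L)Y$.

\section{Estimation of peer influence}

Let $A^{(k)}$ count non-backtracking walks of length $k$. Thus $A^{(0)}=I$, $A^{(1)}=A$, $A^{(2)}=A^2-D$, and $A^{(k+1)}=AA^{(k)}-(D-I)A^{(k-1)}$ for $k\ge2$. For an entire function $\varphi(w)=\sum_k\varphi_kw^k$, put $\varphi[A]=\sum_k\varphi_kA^{(k)}$. This matrix serves as an estimate of $\varphi(P)$.

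To compare two candidates $r<r'$ in $(-1,1)$, set $c=(r+r')/2$ and $\eta=(r'-r)/2$. We use one of the two entire functions
\begin{equation}\label{q}
q_1(w)=\Big(\frac{\sin 2x}{x\sinh 2}\Big)^4,\quad x=\frac{w-c}{\eta};\qquad
q_2(w)=\ell(w)\varsigma(w)^8,\quad \varsigma(w)=\frac{\sin(\kappa\sqrt{w+1})}{\sqrt{w+1}} .
\end{equation}
Here $\kappa=C_0\eta^{-1}\log(e/\eta)$ for a large absolute constant $C_0$, and $\ell$ is the affine function with real coefficients for which $q_2(c+i\eta)=1$. The function $q_1$ is for general networks and $q_2$ is for RDPGs. For either choice $q$, define
\begin{equation}\label{phi}
\psi(w)=-\frac{(w-c)(1-q(w))}{(w-c)^2+\eta^2},\qquad \varphi(w)=c+w+w^2\psi(w).
\end{equation}
These are entire because $q(c\pm i\eta)=1$. Algorithm \ref{alg} gives the estimator. It requires no knowledge of $d$.

\begin{algorithm}[ht]
\caption{Estimation of $\rho$ under arbitrary homophily}\label{alg}
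\KwIn{$A$, $Y$, a bound $\bar\rho<1$ on $|\rho|$, and $q\in\{q_1,q_2\}$}
Take as candidates the multiples of $1/n$ in $[-\bar\rho,\bar\rho]$\;
For candidates $r<r'$, compute $X=D(I-rL)(I-r'L)Y$ and $T(r,r')=X^T\varphi[A]X$\;
Say that $r'$ beats $r$ if $T(r,r')>0$, and that $r$ beats $r'$ otherwise\;
Define the radius of a candidate as its largest distance to a candidate that beats it, or zero if there is none\;
\Return the smallest candidate $\hat\rho$ of minimal radius
\end{algorithm}

\subsection{Asymptotic theory}

Fix $\Gamma\ge4$ and $\bar\rho\in(0,1)$, and let $d=d_n\to\infty$.

\medskip\noindent\textbf{Assumptions}:
\begin{enumerate}
\item[A1.] $\max_{ij}P_{ij}\le\Gamma d/n$ and $n^{-1}\sum_{ij}P_{ij}\ge d/\Gamma$.
\item[A2.] $n^{-1}\sum_i\mu_i^4\le\Gamma$.
\item[A3.] Given $A$, the $V_i$ are independent, with mean zero, variances $\sigma_i^2\ge1/\Gamma$ and fourth moments at most $\Gamma$. Their conditional laws may depend on $A$.
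\item[A4.] $|\rho|\le\bar\rho$.
\item[A5.] (RDPG.) $P_{ij}=U_i^TU_j$ for $i\ne j$, where the $U_i$ lie in the unit ball of a Euclidean space of any dimension.
\end{enumerate}
Let $\mathcal M$ be the class of models satisfying A1--A4, and $\mathcal M^+$ the subclass that also satisfies A5.

\begin{thm}\label{upper}
There is $C=C(\Gamma,\bar\rho)$ such that the following hold for all large $n$.

(a) If $d=o(\log^2n)$, the estimator with $q=q_1$ satisfies
\[
\sup_{\mathcal M}\E|\hat\rho-\rho|\le C\Big(d^{-1/3}+\frac{\sqrt d}{\log n}\Big).
\]

(b) If $d=o(\log^4n)$, the estimator with $q=q_2$ satisfies
\[
\sup_{\mathcal M^+}\E|\hat\rho-\rho|\le C\Big(d^{-1/3}+\frac{d^{1/4}}{\log n}\log\frac{\log n}{d^{1/4}}\Big).
\]
\end{thm}

\textit{Discussion of assumptions:} A1 fixes the order of the average degree and excludes hubs. It allows isolated nodes and any rank. A3 is the usual setting of heteroskedasticity of unknown form \citep{kp}, in which variances may depend on the number of neighbors. A5 is equivalent to $\lambda_{\min}(P)\ge-1$, since in that case $P+I$ is a Gram matrix of unit vectors. It restricts the latent traits to be essentially assortative.

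\textit{Short proof outline:} Suppose that one candidate equals $\rho$, and call the other $\theta$. Then $X=(D-\theta A)R$, which is linear in the edges. We show that
\begin{equation}\label{outline}
T=\omega^T\Phi_\theta(P)\,\omega+\Phi_\theta(0)\sum_i\sigma_i^2d_i^2+O_p(nd),\qquad
\Phi_\theta(\lambda)=c+\lambda-2\theta+(\lambda-\theta)^2\psi(\lambda),
\end{equation}
for a real vector $\omega$ that depends on $(P,\mu,\theta)$. The function $\psi$ is chosen so that $\Phi_\theta$ is negative on the whole possible spectrum of $P$ when $\theta$ is the larger candidate, and positive when $\theta$ is the smaller. The homophily term can then only reinforce the sign of the second term, which has size at least of order $\eta^3nd^2$.

The thresholds come from the accuracy of \eqref{outline}. The approximation error is a negative power of $n$, multiplied by the size of $\varphi$ at distance $\sqrt d$ from the spectrum of $P$. That size is roughly $\exp(\sqrt d/\eta)$ for $q_1$ and $\exp(\kappa d^{1/4})$ for $q_2$. The full proof is in Appendix \ref{pf1}.

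\subsection{Impossibility in denser networks}

Let $\mathcal R_n=\inf_{\tilde\rho}\sup_{\mathcal M}\E|\tilde\rho-\rho|$, where the infimum is over all functions of $(A,Y)$. Define $\mathcal R_n^+$ in the same way with $\mathcal M^+$. Call $[-\delta,\delta]$ \emph{confounded} in a class if the following holds. For each $|\rho|\le\delta$ there is a prior on the models of the class having that value of $\rho$, and the resulting laws $Q_\rho$ of $(A,Y)$ satisfy
\[
\sup_{|\rho|\le\delta}\mathrm{TV}(Q_\rho,Q_0)\to0 .
\]
In that case the minimax risk is at least $(1-o(1))\delta$, by comparing $\rho=\delta$ with $\rho=-\delta$.

\begin{thm}\label{lower}
Let $d\le n/2$. There is an absolute constant $c_0>0$ such that $[-\delta,\delta]$ is confounded in each of the following cases.

(a) In $\mathcal M$, with $\delta=\min(\bar\rho,\,c_0d/\log^2n)$, if $d/\log n\to\infty$.

(b) In $\mathcal M^+$, with $\delta=\min(\bar\rho,\,c_0\sqrt d/\log^2n)$, if $d\ge\log^2n$.

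(c) In $\mathcal M^+$, with $\delta=\bar\rho$, if $d\ge n^\alpha$ for a fixed $\alpha>0$.

The priors use logistic latent space models in which every $P_{ij}$, $i\neq j$, is within one percent of $d/n$. The node effects are affine in the latent positions and the errors are Gaussian. The latent dimension is $O(\log n)$ in (a) and (b), and depends only on $\alpha$ in (c).
\end{thm}

\textit{Short proof outline:} We build a latent space model in which, given $A$, the latent coordinate indexed by $t$ is nearly Gaussian with covariance operator $(I-tL)^{-1}$. Up to negligible terms, the covariance operator of $Y$ is then $(I-\rho L)^{-2}\int(I-tL)^{-1}d\nu_\rho(t)$, where the positive measure $\nu_\rho$ holds the squared outcome coefficients. The nontrivial eigenvalues of $L$ are small. Matching about $\log n$ Taylor coefficients at zero therefore makes this covariance essentially free of $\rho$. See Appendix \ref{pf2}.

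Applying Theorem \ref{lower} along subsequences and combining it with Theorem \ref{upper} gives the main conclusion.

\begin{cor}\label{main}
Let $d\to\infty$ and $d\le n/2$. Then
\[
\mathcal R_n\to0\iff d=o(\log^2n),\qquad\qquad \mathcal R_n^+\to0\iff d=o(\log^4n).
\]
For an absolute constant $C$, moreover, $\mathcal R_n\to\bar\rho$ if $d\ge C\log^2n$, and $\mathcal R^+_n\to\bar\rho$ if $d\ge C\log^4n$. The limit $\bar\rho$ is the worst-case risk of the constant estimator $0$.
\end{cor}

\section{Application Problems}

\subsection{Covariates measured with error}

Algorithm \ref{alg} does not use covariates, and their contribution is absorbed in $\mu$. Below the thresholds, $\rho$ is therefore consistently estimated whether the covariates are observed exactly, mismeasured or omitted. No replicates, validation sample or error covariance are needed. Such information is still needed to estimate the coefficients of mismeasured covariates.

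\subsection{Network homophily correction}

A spectral embedding and its estimated error covariance are functions of $A$. Theorem \ref{lower} thus applies to every estimator that adjusts for them, including the corrected likelihood estimator of \citet{pn}. It also applies to tests: in a confounded interval, no uniformly valid test of $\rho=0$ has nontrivial worst-case power.

This does not contradict the consistency results cited in the introduction. The latent factors in our construction are weak, and their assumptions exclude such factors. The theorem shows that, above the thresholds, some assumption of this kind or some outside information is indispensable.

\section{Conclusion}

With arbitrary latent homophily, peer influence can be learned uniformly from one cross-section exactly when the growing average degree is $o(\log^2n)$, or $o(\log^4n)$ for RDPGs. The thresholds are sharp, but our upper and lower bounds on the rate below them do not match. The results are asymptotic, and we make no claim about finite-sample performance.

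The lower bound uses two features of the model class. Its latent positions are fixed parameters with an exchangeable prior, rather than an i.i.d.\ sample. Its error variances lie in $[0.9,1.1]$ but are proportional to $1/d_i$. Theorem \ref{upper} also covers i.i.d.\ positions (by conditioning) and homoskedastic errors. Whether the thresholds remain sharp in those subclasses is open.

\newpage
\setcounter{section}{0}
\renewcommand{\thesection}{S}
\section{Appendix: Proofs of Results}

Throughout, $n$ is large and $C$ is a constant, depending at most on $\Gamma$ and $\bar\rho$, that may change between lines. Besides standard concentration inequalities, we use one published result.

\medskip\noindent\textbf{Fact} \citep[Theorem 5.2]{lr}. \emph{If the edges are independent and $\bar d\ge\max(n\max_{ij}P_{ij},\log n)$, then $\|A-P\|\le C'\sqrt{\bar d}$ with probability at least $1-n^{-21}$, for an absolute constant $C'$.}

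\subsection{Some propositions and lemmas}\label{lemmas}

This subsection and the next assume the hypotheses of Theorem \ref{upper}, so $d\le\log^4n$.

\begin{lem}\label{test}
Let $\lambda\in\mathbb R$ if $q=q_1$, and $\lambda\ge-1$ if $q=q_2$. For $\theta=c\pm\eta$,
\[
\mp\Phi_\theta(\lambda)\ge\frac{\eta^3}{\eta^2+(\lambda-c)^2},\qquad |\psi(\lambda)|\le\frac{2}{\eta+|\lambda-c|}.
\]
\end{lem}

\begin{proof}
Put $x=(\lambda-c)/\eta$. We first show that
\begin{equation}\label{qb}
|x|(1+|x|)^2|q(\lambda)|\le1 .
\end{equation}
For $q_1$ we have $|q_1|\le\min(2,1/|x|)^4/\sinh^42$, so the left side is at most $32/\sinh^42<1$.

For $q_2$, put $w_0=c+i\eta$. Since $|w_0+1|\le2$, we have $\mathrm{Im}\sqrt{w_0+1}\ge\eta/3$, and hence $|\varsigma(w_0)|\ge\sinh(\kappa\eta/3)/\sqrt2$. Also
\[
|\ell(w)|\le|\varsigma(w_0)|^{-8}\Big(1+\frac{|w-c|}\eta\Big),\qquad|\varsigma(\lambda)|\le\frac{2\kappa}{\sqrt{\lambda+2}},\qquad1+|x|\le\frac{3(\lambda+2)}\eta .
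\]
The left side of \eqref{qb} is thus at most an absolute constant times
$\eta^{-4}\kappa^8e^{-8\kappa\eta/3}\le C_0^8(e/\eta)^{20-8C_0/3}$. This proves \eqref{qb} for large $C_0$.

Substituting \eqref{phi} gives
\[
\Phi_{c\pm\eta}(\lambda)=\eta\,\frac{\mp2+x(x\mp1)^2q(\lambda)}{1+x^2},\qquad
\psi(\lambda)=-\frac{x-xq(\lambda)}{\eta(1+x^2)} .
\]
Both claims now follow from \eqref{qb}.
\end{proof}

\paragraph{The resolvent.} Let $\Delta=C_1(d+\log n)$. By the Fact and Bernstein's inequality, we can choose $C_1\ge\Gamma$ so that
\[
\mathcal E=\{\max_id_i\le\Delta,\ \|A-P\|\le\sqrt\Delta\}
\]
has probability at least $1-n^{-20}$. Call a graph \emph{admissible} if it satisfies these two bounds with the right sides doubled. On $\mathcal E$, every graph within two edge changes of $A$ is admissible.

Let $\mathcal I=[-\Delta,\Delta]$ in case (a) and $\mathcal I=[-1,\Delta]$ in case (b). This interval contains $0$ and the spectrum of $P$. Let $\mathcal C$ be the positively oriented curve of points at distance $K\sqrt\Delta$ from $\mathcal I$, where $K\ge8$ is a large absolute constant. Write $z=1/w$. For large $|w|$, the recursion for $A^{(k)}$ gives the Ihara--Bass identity
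\begin{equation}\label{G}
\sum_{k\ge0}A^{(k)}z^{k+1}=G(w):=\Big(wI+\frac{zD-A}{1-z^2}\Big)^{-1}.
\end{equation}
For an admissible graph and $w$ on or outside $\mathcal C$, the matrix
\[
G^{-1}-(wI-P)=P-A+\frac{zD-z^2A}{1-z^2}
\]
has norm at most $3\sqrt\Delta$. So $G$ is analytic there, and
\begin{equation}\label{contour}
\|G(w)\|\le\frac2{K\sqrt\Delta},\qquad \varphi[A]=\frac1{2\pi i}\oint_{\mathcal C}\varphi(w)G(w)\,dw .
\end{equation}
For inadmissible graphs we set $G=0$, so that the norm bound always holds. The identities below are asserted on $\mathcal E$. Every sum whose expectation we take is deterministically $O(n^{10})$ after normalizing its coefficients, so $\mathcal E^c$ contributes negligibly.

Fix $w\in\mathcal C$. For a pair $e=\{i,j\}$ and a vector $y$, write $y_e=(y_i,y_j)^T$. We identify such two-vectors with $n$-vectors supported on $e$. Let $J$ be the $2\times2$ matrix that swaps coordinates. Superscripts $e$ and $+e$ denote quantities computed with the edge $e$ absent and present, respectively. Since $P_e\le\Delta/n\le1/2$,
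\begin{equation}\label{swap}
\E F(A^e)\le2\,\E F(A)\qquad\text{for every }F\ge0 .
\end{equation}

Adding $e$ adds $N=(zI-J)/(1-z^2)=-(zI+J)^{-1}$ to the $e\times e$ block of $G^{-1}$. Write the $e\times e$ block of $G^e$ as $zI+\gamma_e$, so that $\|\gamma_e\|\le3/(K\sqrt\Delta)\le1/2$. The Woodbury formula gives
\begin{equation}\label{wood}
G^{+e}=G^e+G^e_{\cdot e}(J-\gamma_e)^{-1}G^e_{e\cdot},\qquad
G^{+e}_{e\cdot}=(J+zI)(J-\gamma_e)^{-1}G^e_{e\cdot}.
\end{equation}

\begin{lem}\label{diag}
$\max_i\E|G_{ii}-z|^2\le C/n$ and $\sum_eP_e\E\|\gamma_e\|^2\le C\Delta$.
\end{lem}

\begin{proof}
The $(i,i)$ entry of $G^{-1}G=I$, together with \eqref{wood}, gives
\[
w(G_{ii}-z)=\sum_{e=\{i,j\}}A_e\big[(J-\gamma_e)^{-1}(zI+\gamma_e)\big]_{ii}
=\sum_{e=\{i,j\}}A_e\Big(G^e_{ij}+O\Big(\frac{\|\gamma_e\|}{K\sqrt\Delta}\Big)\Big).
\]
Here the sums run over $j$, and we used that $J$ has zero diagonal. Let $\epsilon^2=\max_i\E|G_{ii}-z|^2$. By \eqref{swap},
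\[
\sum_{e=\{i,j\}}P_e\E|G^e_{ij}|^2\le\frac{2\Delta}n\E\|G\|^2\le\frac Cn,\qquad
\sum_{e\ni i}P_e\E\|\gamma_e\|^2\le4\Delta\epsilon^2+\frac Cn .
\]
Square the first display, and apply Cauchy--Schwarz to its at most $\Delta$ nonzero terms. Since $|z|^2\Delta\le K^{-2}$ and $A_e$ is independent of $G^e$, we obtain $\epsilon^2\le C/n+C'\epsilon^2/K^4$ with $C'$ absolute. Taking $K$ large proves both claims.
\end{proof}

Fix $\theta\in[-1,1]$ and define
\[
u_e=(I-\theta J)\mu_e,\qquad \bar X=(D-\theta A)\mu=\sum_eA_eu_e,\qquad f=G\bar X .
\]

\begin{lem}\label{decouple}
If $a_e\in\mathbb C^2$ are nonrandom and $|a_e|\le\bar a$ for all $e$, then
\[
\E\Big|\sum_eA_e\,a_e^Tf_e-\sum_eP_e\,a_e^T(I+zJ)(f_e+zu_e)\Big|\le C\bar a\Delta^{3/2}\sqrt n .
\]
\end{lem}

\begin{proof}
Put $\zeta_e=|f^e_e|+|u_e|$. We have $|f|\le C\sqrt\Delta\,|\mu|$ by \eqref{contour}, so \eqref{swap} gives $\sum_eP_e\E\zeta_e^2\le C\Delta^2n$. From \eqref{wood} and $\bar X^{+e}=\bar X^e+u_e$,
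\begin{equation}\label{fe}
|f^{+e}-f^e|\le C\zeta_e,\qquad
f^{+e}_e=(I+zJ)(f^e_e+zu_e)+O(\|\gamma_e\|\zeta_e).
\end{equation}
Let $\chi_e=a_e^T(I+zJ)(f^e_e+zu_e)$. The variables $\chi_e,\zeta_e,\gamma_e$ do not depend on $A_e$. The quantity to be bounded equals
\[
\sum_eA_e(a_e^Tf_e-\chi_e)+\sum_e(A_e-P_e)\chi_e+\sum_eP_ea_e^T(I+zJ)(f^e_e-f_e).
\]

\noindent\textbf{Terms 1 and 3:} By \eqref{fe}, Cauchy--Schwarz and Lemma \ref{diag}, the first sum has expected modulus at most $C\bar a\sum_eP_e\E(\|\gamma_e\|\zeta_e)\le C\bar a\Delta^{3/2}\sqrt n$. A term of the third sum vanishes unless $A_e=1$. So that sum has expected modulus at most $C\bar a\sum_eP_e^2\E\zeta_e\le C\bar a\Delta^{5/2}$.

\noindent\textbf{Term 2:} Write $\nabla_eF=F^{+e}-F^e$. For $e\ne e'$, averaging over $A_e$ and $A_{e'}$ gives
\[
\E\big[(A_e-P_e)\chi_e(A_{e'}-P_{e'})\overline{\chi_{e'}}\big]
=P_e(1-P_e)P_{e'}(1-P_{e'})\,\E\big[\nabla_{e'}\chi_e\,\overline{\nabla_e\chi_{e'}}\big].
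\]
The second moment of the second sum is therefore at most
\[
\sum_eP_e\E|\chi_e|^2+\sum_{e\ne e'}P_eP_{e'}\E|\nabla_{e'}\chi_e|^2 .
\]
The first part is at most $C\bar a^2\Delta^2n$. By \eqref{swap} and \eqref{fe}, the second part is at most
\[
C\bar a^2\sum_{e'}P_{e'}\E\sum_eP_e|(\nabla_{e'}f)_e|^2\le C\bar a^2\Delta\sum_{e'}P_{e'}\E\zeta_{e'}^2\le C\bar a^2\Delta^3n. \qedhere
\]
\end{proof}

Define the nonrandom quantities
\[
b=\sum_eP_eu_e,\quad b'=\sum_eP_eJu_e,\quad m_0=\sum_eP_e|u_e|^2,\quad m_1=\sum_eP_eu_e^TJu_e .
\]

\begin{prop}\label{approx}
For $w\in\mathcal C$ and $|\theta|\le1$, put $\mathcal Q=(D-\theta A)G(D-\theta A)$ and
\begin{align*}
H_\theta(w)&=(b+zb')^T(wI-P)^{-1}(b+zb')+zm_0+z^2m_1,\\
H'_\theta(w)&=\sum_i\sigma_i^2\big\{z(1-\theta z)^2d_i^2+\theta^2z(1-z^2)d_i\big\}.
\end{align*}
Then $\E\big[1_{\mathcal E}\,|R^T\mathcal QR-H_\theta(w)-H_\theta'(w)|\big]\le C\Delta^{5/2}n^{3/4}$.
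\end{prop}

\begin{proof}
Write $\approx$ for equality on $\mathcal E$ up to an error with this expected size. We have $\|\mathcal Q\|\le C\Delta^{3/2}$. By A2 and A3, the variance of $R^T\mathcal QR$ given $A$ is at most $Cn\|\mathcal Q\|^2$. Hence
\[
R^T\mathcal QR\approx\bar X^Tf+\sum_i\sigma_i^2\mathcal Q_{ii}.
\]

\noindent\textbf{The latent part:} A2 gives $\max_i|\mu_i|\le Cn^{1/4}$. Lemma \ref{decouple} with $a_e=u_e$ yields
\[
\bar X^Tf\approx(b+zb')^Tf+zm_0+z^2m_1 .
\]
Let $y=(wI-P)^{-1}(b+zb')$. Then $|y|\le C\sqrt{\Delta n}$. From $wy=b+zb'+Py$ and $\max P_{ij}\le\Delta/n$, we get $\max_i|y_i|\le C\Delta n^{1/4}$. Multiplying $G^{-1}f=\bar X$ by $y^T$ gives
\[
w\,y^Tf+\sum_eA_e(Ny_e)^Tf_e=y^T\bar X .
\]
Apply Lemma \ref{decouple} with $a_e=Ny_e$, and note that $N(I+zJ)=-J$. The sum is then $\approx-y^TPf-zy^Tb'$. Also $y^T\bar X\approx y^Tb$, because its variance is at most $C\Delta n\max_i|y_i|^2$. Therefore
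\[
(b+zb')^Tf=y^T(wI-P)f\approx y^T(b+zb'),
\]
and so $\bar X^Tf\approx H_\theta(w)$.

\noindent\textbf{The error part:} Let $\Lambda=(1-\theta z)D-\theta(w-z)I$. By \eqref{G}, $D-\theta A=\Lambda+\theta(1-z^2)G^{-1}$. Thus
\[
\mathcal Q=\Lambda G\Lambda+2\theta(1-z^2)\Lambda+\theta^2(1-z^2)^2G^{-1}.
\]
Since $(1-z^2)(G^{-1})_{ii}=w-z+zd_i$, expanding gives
\[
\mathcal Q_{ii}=z(1-\theta z)^2d_i^2+\theta^2z(1-z^2)d_i+\Lambda_{ii}^2(G_{ii}-z).
\]
On $\mathcal E$ we have $|\Lambda_{ii}|\le C\Delta$, so Lemma \ref{diag} gives $\sum_i\sigma_i^2\mathcal Q_{ii}\approx H'_\theta(w)$.
\end{proof}

\subsection{Proof of Theorem 1}\label{pf1}

Let $\eta_n$ be a sufficiently large constant times the bracketed rate in the theorem, and consider pairs of candidates with $\eta\ge\eta_n$.

\noindent\textbf{Size of $\varphi$:} On $\mathcal C$ we have $|\varphi|\le C\Delta(1+|q|)$. In case (a), $|\mathrm{Im}\,w|\le K\sqrt\Delta$, so $|q_1|\le Ce^{8K\sqrt\Delta/\eta}$. In case (b), we have $|\mathrm{Im}\sqrt{w+1}|^2\le\mathrm{dist}(w,[-1,\infty))\le K\sqrt\Delta$ and $|w+1|\ge1$, so $|q_2|\le C\Delta\eta^{-1}\exp(8\kappa\sqrt K\Delta^{1/4})$.

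If $d\ge\log n$, the second term of the rate makes these exponents an arbitrarily small multiple of $\log n$. If $d<\log n$, the term $d^{-1/3}$ makes them $o(\log n)$. In all cases,
\begin{equation}\label{size}
\sup_{\mathcal C}|\varphi|\le n^{1/16}.
\end{equation}

\noindent\textbf{A good event:} The error in Proposition \ref{approx} is a quadratic polynomial in $\theta$. Its supremum over $[-1,1]$ is thus bounded by a constant times its largest modulus at $\theta\in\{-1,0,1\}$. The curve $\mathcal C$ has length $O(\Delta)$. By the inequalities of Markov and Chernoff, with probability at least $1-n^{-1/9}$ the event $\mathcal E$ holds and
\[
\oint_{\mathcal C}\sup_{|\theta|\le1}|R^T\mathcal QR-H_\theta-H'_\theta|\,|dw|\le n^{7/8},\qquad
|R|^2\le n^{5/4},\qquad \frac{nd}{2\Gamma}\le\sum_id_i\le2\Gamma nd .
\]
We work on this event.

Let $r_0$ be a candidate within $1/n$ of $\rho$. Let $\theta$ be any candidate with $|\theta-r_0|\ge2\eta_n$, and let $T$ be the statistic for this pair, so that $\theta=c\pm\eta$. Since $DL=A$,
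\[
X=(D-\theta A)\{R+(\rho-r_0)LY\}.
\]
The matrix $L$ is a self-adjoint contraction in the inner product with weights $\max(d_i,1)$. Hence $|LY|\le C\sqrt\Delta\,|R|$. By \eqref{contour} and \eqref{size}, dropping $(\rho-r_0)LY$ changes $T$ by $O(\Delta^3n^{5/16})$. Therefore
\begin{equation}\label{T}
T=\frac1{2\pi i}\oint_{\mathcal C}\varphi\,(H_\theta+H'_\theta)\,dw+O(n^{15/16}).
\end{equation}

\noindent\textbf{The integral of $H'_\theta$:} The first three Taylor coefficients of $\varphi$ are $c$, $1$ and $\psi(0)$. The integral thus equals
\[
\Phi_\theta(0)\sum_i\sigma_i^2d_i^2+\theta^2(c-\psi(0))\sum_i\sigma_i^2d_i .
\]
Lemma \ref{test} gives $|\theta\psi(0)|\le2$, so the second term is $O(nd)$.

\noindent\textbf{The integral of $H_\theta$:} Put $v=Pb+b'$. Since $wb+b'=(wI-P)b+v$,
\[
w^2H_\theta(w)=w(|b|^2+m_0)+(b^TPb+2b^Tb'+m_1)+v^T(wI-P)^{-1}v .
\]
Multiply by $\varphi(w)/w^2=cz^2+z+\psi(w)$ and integrate. The function $(cz^2+z)(wI-P)^{-1}$ is $O(|w|^{-2})$ at infinity and integrates to zero. The integral is therefore
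\begin{equation}\label{int}
c(|b|^2+m_0)+b^TPb+2b^Tb'+m_1+v^T\psi(P)v .
\end{equation}

Now $b=\mathrm{diag}(P\one)\mu-\theta P\mu$ and $b'=P\mu-\theta\,\mathrm{diag}(P\one)\mu$. Set $\tilde\mu=(1-\theta^2)\mu$ and $\omega=b+\tilde\mu$. Then
\[
b'=P\tilde\mu-\theta b,\qquad v=(P-\theta I)\omega+\theta\tilde\mu .
\]
By A1 and A2, $\|P\|=O(d)$, $|\tilde\mu|=O(\sqrt n)$, $|b|=O(d\sqrt n)$, and $m_0,m_1=O(nd)$. Consequently
\[
|b|^2=|\omega|^2+O(nd),\qquad b^TPb+2b^Tb'=\omega^T(P-2\theta I)\omega+O(nd).
\]
Lemma \ref{test} gives $\|(P-\theta I)\psi(P)\|\le2$ and $\|\psi(P)\|\le2/\eta=O(d)$. Hence
\[
v^T\psi(P)v=\omega^T(P-\theta I)^2\psi(P)\omega+O(nd).
\]
So \eqref{int} equals $\omega^T\Phi_\theta(P)\omega+O(nd)$. With \eqref{T}, this proves \eqref{outline}, simultaneously for all such $\theta$.

\noindent\textbf{Conclusion:} By Lemma \ref{test}, $\mp\Phi_\theta(P)$ is positive semidefinite. Also $\mp\Phi_\theta(0)\ge\eta^3$, because $\eta^2+c^2\le1$. Cauchy--Schwarz gives $\sum_i\sigma_i^2d_i^2\ge nd^2/(4\Gamma^3)$. Hence
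\[
\mp T\ge\frac{\eta^3nd^2}{4\Gamma^3}-Cnd>0\qquad\text{for }\theta=c\pm\eta,
\]
since $\eta\ge\eta_n$ and $\eta_n$ exceeds a large multiple of $d^{-1/3}$. In both cases $r_0$ beats $\theta$.

It follows that $r_0$ has radius less than $2\eta_n$, while every candidate at distance at least $2\eta_n$ from $r_0$ has radius at least $2\eta_n$. Thus $|\hat\rho-\rho|\le2\eta_n+1/n$ on the good event. Its complement adds at most $2n^{-1/9}$ to the risk. \qed

\subsection{Proof of Theorem 2}\label{pf2}

We first construct the outcome coefficients. For a signed measure $\beta$, let $|\beta|$ be its variation and $\|\beta\|$ the total mass of $|\beta|$. Let $[t]$ be the unit mass at $t$. In the next two lemmas all constants are absolute.

\begin{lem}\label{rule}
Let $M\ge2$ be an integer and $\tau>0$. There are a set $\mathcal T$ of at most $8M$ points, and signed measures $\beta_1,\beta_2$ on $\mathcal T\cup\{0\}$, such that
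\[
\|\beta_j\|\le C\tau^{-j},\qquad\int t^k\,d\beta_j(t)=1\{k=j\}\quad(0\le k\le M).
\]
We can take either (i) $\mathcal T\subset\{\tau\le|t|\le t^*\}$ with $t^*=4M\tau$, or (ii) $\mathcal T\subset[\tau,t^*]$ with $t^*=64M^2\tau$.
\end{lem}

\begin{proof}
By scaling, assume $\tau=1$. The measure $\pi=([1]-[-1])/2$ acts on polynomials, by $F\mapsto\int F(\cdot+t)\,d\pi(t)$, as $\sinh\partial$, where $\partial$ is differentiation. Write $\mathrm{arcsinh}\,y=\sum_{k\ge0}(-1)^ka_ky^{2k+1}$. The $a_k>0$ are the Taylor coefficients of $\arcsin$, so $\sum_ka_k<2$.

The convolution power $\pi^{*(2k+1)}$ annihilates polynomials of degree at most $2k$. Therefore $\beta=\sum_{k<M}(-1)^ka_k\pi^{*(2k+1)}$ acts as $\partial$ on polynomials of degree at most $2M$. It satisfies $\|\beta\|<2$ and is supported on the integers in $(-2M,2M)$.

For (i), take $\beta$ and $\beta^{*2}/2$. For (ii), take the images of $\beta^{*2}/2$ and $\beta^{*4}/24$ under $t\mapsto t^2$.
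\end{proof}

\begin{lem}\label{match}
In the setting of Lemma \ref{rule}, let $\delta=\varepsilon\tau$ with $\varepsilon>0$ sufficiently small. There are a function $S$ and, for each $|\rho|\le\delta$, a nonnegative measure $\nu_\rho$ on $\mathcal T\cup\{0\}$ with the following properties. First, $\nu_\rho(\mathcal T)\le C\varepsilon$ and $|\nu_\rho(\{0\})-1|\le C\varepsilon$. Second, whenever $t^*|x|\le1/2$, we have $S(x)\ge1$ and
\[
\Big|\int\frac{d\nu_\rho(t)}{1-tx}-(1-\rho x)^2S(x)\Big|\le C(t^*|x|)^{M+1}.
\]
\end{lem}

\begin{proof}
Let $\nu$ be the restriction of $16(\delta|\beta_1|+\delta^2|\beta_2|)$ to $\mathcal T$, so that $\|\nu\|\le C\varepsilon$. Put $S(x)=1+\int(1-tx)^{-1}d\nu(t)$. The identity
\[
\frac{(1-\rho x)^2}{1-tx}=\frac{(1-\rho/t)^2}{1-tx}+\frac{2\rho}t-\frac{\rho^2}{t^2}-\frac{\rho^2x}t
\]
gives
\[
(1-\rho x)^2S(x)=\int\frac{(1-\rho/t)^2}{1-tx}\,d\nu(t)+e_0+e_1x+\rho^2x^2,
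\]
where $e_0=1+\int(2\rho/t-\rho^2/t^2)\,d\nu$ and $e_1=-2\rho-\rho^2\int t^{-1}d\nu$. Define
\[
\nu_\rho=(1-\rho/t)^2\nu+e_0[0]+e_1\beta_1+\rho^2\beta_2 .
\]
On $\mathcal T$ we have $|\rho/t|\le\varepsilon$. For small $\varepsilon$, therefore, $(1-\rho/t)^2\ge1/4$ and $|e_1|\le3\delta$, which makes $\nu_\rho$ nonnegative on $\mathcal T$. The mass bounds follow from $\|e_1\beta_1\|+\|\rho^2\beta_2\|\le C\varepsilon$. Finally,
\[
\int\frac{d\beta_j(t)}{1-tx}=x^j+\int\frac{(tx)^{M+1}}{1-tx}\,d\beta_j(t),
\]
which gives the error bound.
\end{proof}

\noindent\textbf{Choice of parameters:} Absolute constants will be fixed in the order $B$, $\varepsilon$, $B'$, $c_1$, $c_0$. Take $\tau=\delta/\varepsilon$. Use rule (i) with $M=\lceil\log n\rceil$ for part (a), rule (ii) with $M=\lceil\log n\rceil$ for part (b), and rule (ii) with $M=\lceil1/\alpha\rceil+1$ for part (c). Given $c_1\in(0,1)$, a small enough $c_0$ ensures
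\begin{equation}\label{tstar}
t^*\le c_1\min(\sqrt d,\ d/\log n).
\end{equation}
In (a) this uses $\delta\le\min(1,c_0d/\log^2n)\le\sqrt{c_0d}/\log n$. In (b) it uses $\sqrt d\le d/\log n$. In (c), $t^*$ is bounded.

\medskip\noindent\textbf{The prior:} Let $m=|\mathcal T|$. Let $\Xi$ be an $n\times m$ matrix of latent positions, with rows $\Xi_i$ and columns $\xi_t$, $t\in\mathcal T$. Put $p=d/n$ and
\[
h_{ij}=\frac1d\sum_{t\in\mathcal T}\Big(t\,\xi_{it}\xi_{jt}-\frac{\xi_{it}^2+\xi_{jt}^2}2\Big),\qquad
P_{ij}=\frac{pe^{h_{ij}}}{1-p+pe^{h_{ij}}}\quad(i\ne j).
\]
Let $\mathcal H$ be the space of matrices whose columns sum to zero, and let
\[
\mathcal U=\Big\{\Xi\in\mathcal H:\ \max_i|\Xi_i|^2\le B\log n,\quad \sum_i(\Xi_i^Ta)^4\le B^2n\ \text{ for all unit }a\in\mathbb R^m\Big\}.
\]
On $\mathcal U$ we have $\|\Xi\|^2\le Bn$. Give $\Xi$ the density on $\mathcal H$ proportional to
\[
1_{\mathcal U}(\Xi)\prod_{i<j}(1-p+pe^{h_{ij}}).
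\]
This prior does not depend on $\rho$, so neither does the marginal law of $A$. The product cancels the denominators of the Bernoulli likelihood. Hence the posterior density of $\Xi$ given $A$ is exactly proportional to
\begin{equation}\label{post}
1_{\mathcal U}(\Xi)\exp\Big(-\frac1{2d}\sum_{t\in\mathcal T}\xi_t^T(D-tA)\xi_t\Big).
\end{equation}

With $\upsilon$ independent and uniform on $[-1/4,1/4]$, set
\[
\mu=\sum_{t\in\mathcal T}\nu_\rho(\{t\})^{1/2}\,\xi_t+(1-\rho)\upsilon\one .
\]
Put $\lambda_*=B'(d^{-1/2}+d^{-1}\log n)$, which tends to zero. Let $\mathcal A$ be the set of graphs such that
\[
0.98d\le d_i\le1.02d\ \text{ for all }i,\qquad\|A-p\one\one^T\|\le d\lambda_*/2 .
\]
Given $A$, let the $V_i$ be independent centered Gaussians. Their variances are $\nu_\rho(\{0\})d/d_i$ if $A\in\mathcal A$, and $1$ otherwise.

\medskip\noindent\textbf{The models belong to the class:} For small $\varepsilon$, the error variances lie in $[0.9,1.1]$, and
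\[
\Big(n^{-1}\sum_i\mu_i^4\Big)^{1/4}\le\{B\nu_\rho(\mathcal T)\}^{1/2}+\frac12\le1 .
\]
So A2 and A3 hold. On $\mathcal U$, \eqref{tstar} gives $|h_{ij}|\le B(1+t^*)d^{-1}\log n\le10^{-3}$ for small $c_1$. So $P_{ij}/p\in[0.995,1.005]$ for $i\neq j$, and A1 holds. Moreover,
\begin{equation}\label{link}
P_{ij}=pe^{(1-p)h_{ij}}+O(p^2h_{ij}^2)\qquad(i\ne j).
\end{equation}

In (b) and (c), every $t\in\mathcal T$ is positive. The full matrix $(pe^{(1-p)h_{ij}})$ is then positive semidefinite by the Schur product theorem, and its diagonal entries are at most $0.6$. Since $t^*=O(\log^2n)$, the remainder in \eqref{link} has norm $O((1+t^*)^2n^{-1}\log^2n)=o(1)$. Thus $\lambda_{\min}(P)\ge-1$, which is A5.

\medskip\noindent\textbf{The graph is in $\mathcal A$ with high probability:} Fix $\Xi\in\mathcal U$. Then
\[
\|(h_{ij})\|\le\frac{Bn(\log n+t^*)}d,\qquad
\max_i\sum_jh_{ij}^2\le\frac{2B^2n(\log^2n+t^{*2}\log n)}{d^2}.
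\]
Off the diagonal, $P_{ij}-p=p(1-p)h_{ij}+O(ph_{ij}^2)$. By \eqref{tstar}, it follows that $\|P-p\one\one^T\|\le C(\log n+\sqrt d)$, with $C$ depending only on $B$.

The Fact and Chernoff's inequality now give $\Pr(A\in\mathcal A\mid\Xi)\to1$, uniformly on $\mathcal U$, for a suitable $B'$ depending only on $B$. We then decrease $c_1$ so that $t^*\lambda_*\le1/4$. It remains to compare the conditional laws of $Y$, uniformly over $A\in\mathcal A$ and $|\rho|\le\delta$.

\medskip\noindent\textbf{The posterior is nearly Gaussian:} Fix $A\in\mathcal A$. For $\xi\perp\one$ we have $|\xi^TA\xi|\le d\lambda_*|\xi|^2/2$. So the quadratic form $(D-tA)/d$ on $\one^\perp$ has eigenvalues in $[1/2,2]$. Without its indicator, \eqref{post} is therefore a Gaussian law $\mathcal N_A$ on $\mathcal H$, with independent columns of covariance at most $2I$.

Since $m\le8\lceil\log n\rceil$, a chi-square tail bound gives $\max_i|\Xi_i|^2\le B\log n$ with $\mathcal N_A$-probability $1-o(1)$, for an absolute $B$. For a fixed unit vector $a$, Gaussian concentration gives $\|\Xi a\|_4\le(12n)^{1/4}+n^{1/4}$ except with probability $e^{-\sqrt n/4}$. A $1/2$-net of the unit sphere has at most $5^m=n^{O(1)}$ points. Hence $\mathcal N_A(\mathcal U)\to1$ for an absolute $B$. We may thus replace the posterior by $\mathcal N_A$, at a cost $o(1)$ in total variation.

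\medskip\noindent\textbf{Removing the mean:} Use the inner product $\langle x,y\rangle=x^TDy/d$, in which $L$ is self-adjoint. Let $x^\circ$ be the projection of $x$ onto $\mathcal V=\{x:\one^TDx=0\}$. This projection commutes with $L$.

The matrix $D^{-1/2}AD^{-1/2}$ differs from a positive semidefinite matrix of rank one by at most $\lambda_*$ in norm. By Weyl's inequality, all its eigenvalues except the top one, which is $1$, lie in $[-\lambda_*,\lambda_*]$. So $L$ has norm at most $\lambda_*$ on $\mathcal V$.

We have $Y=\upsilon\one+W$, where
\[
W=(I-\rho L)^{-1}\Big(\sum_t\nu_\rho(\{t\})^{1/2}\xi_t+V\Big)=\bar W\one+W^\circ .
\]
Since $\one^TDL=\one^TD$, the coefficient $\bar W=\one^TDW/\one^TD\one$ has variance $O(1/n)$. Given $W$, the laws of $\upsilon+\bar W$ and $\upsilon$ are within $2|\bar W|$ in total variation. So the law of $Y$ is within $o(1)$ of the law of $\upsilon\one+W^\circ$. It suffices to show that $W^\circ$ is close in law to a vector that does not depend on $\rho$.

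\medskip\noindent\textbf{The covariance of $W^\circ$:} All operators below act on $(\mathcal V,\langle\cdot,\cdot\rangle)$. The vector $V^\circ$ has covariance $\nu_\rho(\{0\})I$.

The map $\xi\mapsto x=\xi^\circ$ is a linear bijection from $\one^\perp$ onto $\mathcal V$. Its inverse is $\xi=x-\bar x\one$, where $\bar x=\one^Tx/n$. Hence
\[
\frac{\xi^T(D-tA)\xi}d=\langle x,(I-tL)x\rangle+(1-t)\,\bar x^2\,\frac{\one^TD\one}d .
\]
For $x\in\mathcal V$ we have $\bar x=(\one-D\one/d)^Tx/n$. On $\mathcal A$ we have $|\one-D\one/d|\le\lambda_*\sqrt n/2$. The last term is therefore a quadratic form of rank at most one and of norm $O((1+t^*)\lambda_*^2)=O(\lambda_*)$. Since $\|tL\|\le1/4$, the covariance of $\xi_t^\circ$ equals $(I-tL)^{-1}$ up to $O(\lambda_*)$ in Hilbert--Schmidt norm.

Sum over $t$, recalling that $\nu_\rho(\mathcal T)\le1$, and apply Lemma \ref{match} to each eigenvalue of $L$. In Hilbert--Schmidt norm,
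\begin{align*}
\mathrm{Cov}(W^\circ)&=(I-\rho L)^{-2}\int(I-tL)^{-1}d\nu_\rho(t)+O(\lambda_*)\\
&=S(L)+O\big(\lambda_*+\sqrt n\,(t^*\lambda_*)^{M+1}\big).
\end{align*}
In (a) and (b), $\sqrt n\,(t^*\lambda_*)^{M+1}\le\sqrt n\,4^{-\log n}\to0$. In (c), $t^*\lambda_*=O(n^{-\alpha/2})$ and $\alpha(M+1)>1$, so this term again tends to zero.

Finally, $S(L)\succeq I$, and $S$ does not depend on $\rho$. The formula for the Kullback--Leibler divergence between Gaussians and Pinsker's inequality show that the law of $W^\circ$ is within $o(1)$ of $N(0,S(L))$ in total variation. This holds uniformly over $A\in\mathcal A$ and $|\rho|\le\delta$. Therefore $\sup_{|\rho|\le\delta}\mathrm{TV}(Q_\rho,Q_0)\to0$. \qed

\end{document}
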